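\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\eps}{\varepsilon}
\newcommand{\kk}{\kappa}
\newcommand{\ld}{\lambda}
\newcommand{\les}{\lesssim}
\newcommand{\cL}{\mathcal L}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The periodic cubic NLS below $L^2$]{Non-existence for the periodic cubic NLS in the full subcritical range below $L^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $s>-\frac12$ and every initial datum in $H^s(\T)\setminus L^2(\T)$, the cubic nonlinear Schr\"odinger equation (NLS) on the circle has no solution that is a limit of smooth solutions. This was known for $s>-\frac18$. In the focusing case the exponent $-\frac12$ cannot be lowered: for $s<-\frac12$, smooth solutions are dense in $C([-T,T];H^s(\T))$. We also show that the Wick ordered cubic NLS is globally well-posed in $H^s(\T)$ for $s\ge-\frac13$, and that this range is optimal in the focusing case. The proofs are based on the Riccati equation attached to the Lax pair.
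\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The cubic NLS on the circle}
The subject of this paper is the initial value problem
\begin{equation}\label{NLS}
i\dt u+\dx^2u=2\sigma|u|^2u,\qquad u|_{t=0}=u_0,\qquad (x,t)\in\T\times\R,
\end{equation}
where $\T=\R/2\pi\Z$ and $\sigma=1$ (defocusing) or $\sigma=-1$ (focusing). The substitution $u\mapsto\sqrt2\,\bar u$ gives the normalization of \cite{GO}.

Two Sobolev exponents are distinguished by the symmetries of the equation. Scaling singles out $s=-\frac12$, at and below which norm inflation occurs \cite{CCT,Ki,OW1}. Galilean invariance singles out $s=0$. Bourgain \cite{B} proved global well-posedness in $L^2(\T)$, and Molinet \cite{M} showed that the solution map is discontinuous for $s<0$.

Guo and Oh \cite{GO} found that existence itself fails. If $-\frac18<s<0$ and $u_0\in H^s\setminus L^2$, then no solution with datum $u_0$ is a limit of smooth solutions in $C([-T,T];H^s)$. The same holds for $\mathcal FL^p\setminus L^2$, $p<\infty$; see \cite{OW2}. To our knowledge the exponent $-\frac18$ has not been improved; compare the recent accounts in \cite{D,P}. On the line, by contrast, Harrop-Griffiths, Killip and Vi\c san \cite{HKV} proved well-posedness for all $s>-\frac12$. Our main result covers this whole range on the circle.

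\begin{theorem}[Non-existence]\label{THM:1}
Let $\sigma=\pm1$, $s\in(-\frac12,0)$ and $u_0\in H^s(\T)\setminus L^2(\T)$. For no $T>0$ is there a function $u\in C([0,T];\mathcal D'(\T))$ such that
\begin{itemize}
\item[(i)] $u(0)=u_0$;
\item[(ii)] there are smooth solutions $u_j$ of \eqref{NLS} with $u_j(0)\rightharpoonup u_0$ weakly in $H^s(\T)$ and $u_j\to u$ in $\mathcal D'(\T\times(0,T))$.
\end{itemize}
In fact, any sequence of smooth solutions whose data are bounded in $H^s(\T)$ and satisfy $\|u_j(0)\|_{L^2}\to\infty$ tends to zero in $\mathcal D'(\T\times\R)$.
\end{theorem}

Condition (ii) is weaker than convergence in $C([-T,T];H^s)$, and $u$ is not required to solve the equation in any sense. Since $\mathcal FL^p\subset H^s$ for $s<\frac1p-\frac12$, the Fourier--Lebesgue case is included.

It is natural to ask whether $-\frac12$ is the true threshold. For the focusing equation it is, and below it the conclusion is reversed.

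\begin{theorem}[Density below the scaling exponent]\label{THM:2}
Let $\sigma=-1$, $s<-\frac12$ and $T>0$. Then the smooth solutions of \eqref{NLS} are dense in $C([-T,T];H^s(\T))$.
\end{theorem}

Thus, for $s<-\frac12$, \emph{every} continuous curve in $H^s$ satisfies (ii), even with uniform convergence in $H^s$. Being a limit of smooth solutions then imposes no restriction at all.

\subsection{The Wick ordered equation}
If $u$ solves \eqref{NLS} and $\mu=\fint|u|^2dx$, then $v=e^{4i\sigma\mu t}u$ solves
\begin{equation}\label{WNLS}
i\dt v+\dx^2v=2\sigma\Big(|v|^2-2\fint|v|^2dx\Big)v.
\end{equation}
This equation was proposed in \cite{OS} as the model to study below $L^2$. Guo and Oh \cite{GO} constructed solutions in $H^s$ for $s>-\frac18$, without uniqueness or continuous dependence. Global $H^s$ bounds for $s>-\frac12$ are due to Killip, Vi\c san and Zhang \cite{KVZ}; see also Koch and Tataru \cite{KT1} for the line. Global well-posedness holds in $\mathcal FL^p$, $p<\infty$ \cite{GH,OW2}. Deya \cite{D} has recently announced an almost sure construction for defocusing white noise data. Well-posedness in $H^s$ has remained open for every $s<0$.

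\begin{theorem}\label{THM:3}
\textup{(i)} Let $\sigma=\pm1$ and $-\frac13\le s<0$. For every $T>0$, the solution map of \eqref{WNLS} extends uniquely from smooth data to a continuous map $H^s(\T)\to C([-T,T];H^s(\T))$.

\textup{(ii)} Let $\sigma=-1$, and let $v\ne0$ be a smooth solution of \eqref{WNLS}. There are smooth solutions $v_N$ such that $v_N(0)\to v(0)$ in $H^s(\T)$ for all $s<-\frac13$, but $v_N\not\to v$ in $C([0,T];\mathcal D'(\T))$ for every $T>0$.

\textup{(iii)} Let $\sigma=\pm1$ and $-\frac12<s<0$. The common solution map of \eqref{NLS} and \eqref{WNLS} modulo constant phases extends uniquely to a continuous map $H^s/S^1\to C([-T,T];H^s/S^1)$.
\end{theorem}

Uniqueness here is meant among limits of smooth solutions, as in \cite{KV,HKV}.

The argument in \cite{GO} first proves compactness of solutions of \eqref{WNLS} and then uses the fast phase $e^{4i\sigma\mu t}$. We keep the second idea and dispense with the first. From the Lax pair we build functions $h\approx(2\kk+\dx)^{-1}\sigma\bar u$ and $\rho$ such that
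\[
\dt h=i\Big(4\sigma\mu-2\fint\rho^2dx\Big)h+\cL h,
\]
where $\cL h$ is controlled by the $H^s$-norm of $u$ for any $s>-\frac12$. All divergences are thereby collected in one scalar. For large $\kk$, the term $\fint\rho^2$ is a small fraction of $\mu$, and Theorem \ref{THM:1} follows. Wick ordering removes $\mu$ and leaves $\fint\rho^2$. A soliton of mass $M$ at frequency $N$ contributes about $M^3/N^2$ to this term, which explains the exponent $-\frac13$.

Several tools are borrowed. The a priori bound is that of \cite{KVZ}. The method of commuting flows is due to Killip and Vi\c san \cite{KV}, and the approximating flow is that of \cite{HKV}. Up to an exponential factor, $h$ is a component of the spin field in the gauge equivalence with the Heisenberg ferromagnet \cite{ZT}. Passing to the quotient by phases goes back to \cite{M}; see also \cite{JS}. Strichartz estimates on frequency-dependent time intervals were used in \cite{BGT,KTz}, and Darboux transformations were used to prove stability in \cite{MP,KT2}.

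\begin{remark}\rm
We do not settle the endpoint $s=-\frac12$ of Theorem \ref{THM:1}. For the defocusing equation, we also leave open whether Theorem \ref{THM:1} persists below $-\frac12$, and whether Theorem \ref{THM:3}\,(i) holds for $-\frac12<s<-\frac13$.
\end{remark}

Sections \ref{SEC:not} and \ref{SEC:sp} fix notation and norms, and Section \ref{SEC:ric} contains the basic identities. Theorem \ref{THM:3} is proved in Sections \ref{SEC:mod}--\ref{SEC:wick}. Theorem \ref{THM:1} is proved in Section \ref{SEC:non}, using only Sections \ref{SEC:not}--\ref{SEC:ric}. Section \ref{SEC:dense} proves Theorem \ref{THM:2}.

\section{Notations}\label{SEC:not}

We write $\fint=\frac1{2\pi}\int_\T dx$ and $\widehat f(k)=\fint fe^{-ikx}$. The norm $\|\cdot\|_p$ is that of $L^p(\T)$ with normalized measure. A prime denotes $\dx$, and $\dx^{-1}$ is the mean-zero primitive. Throughout,
\[
r=\sigma\bar u,\qquad \mu=\|u\|_2^2,\qquad \sigma_3=\operatorname{diag}(1,-1),\qquad a\wedge b=a_1b_2-a_2b_1.
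\]
We abbreviate $C([-T,T];H^a)$ to $C_TH^a$. The multiplier $P_{\le N}$ has a smooth even symbol, equal to $1$ on $[-N,N]$ and supported in $[-2N,2N]$. The flow of \eqref{NLS} on smooth data, which is global, is denoted by $\Phi_t$. In Sections \ref{SEC:sp}--\ref{SEC:non} we fix $s\in(-\frac12,0)$, and implicit constants may depend on it.

\section{Function spaces}\label{SEC:sp}

For $\kk\ge1$, set $\|f\|_{H^a_\kk}^2=\sum_k(\kk^2+k^2)^a|\widehat f(k)|^2$ and
\[
\|f\|_{X_\kk}=\kk^{-\frac12-s}\|f\|_{H^{1+s}_\kk},\qquad \|f\|_{Z_\kk}=\kk^{-\frac12-s}\|f\|_{H^s_\kk}.
\]
We drop the subscript $\kk$ when it is clear. Note that
\begin{equation}\label{mono}
\|f\|_{Z_\ld}\le(\kk/\ld)^{\frac12+s}\|f\|_{Z_\kk}\qquad(\ld\ge\kk).
\end{equation}
A bounded set $K\subset H^s$ is precompact if and only if $\sup_{f\in K}\|f\|_{H^s_\kk}\to0$ as $\kk\to\infty$.

\begin{lemma}
Uniformly in $\kk\ge1$,
\begin{gather}
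\|f\|_\infty\les\|f\|_X,\qquad \|fg\|_X\les\|f\|_\infty\|g\|_X+\|f\|_X\|g\|_\infty,\label{p1}\\
\|fg\|_X\les\|f\|_X\big(\|g\|_\infty+\kk^{-1}\|g'\|_\infty\big),\label{p2}\\
\|fg\|_Z+\Big|\fint fg\Big|\les\|f\|_X\|g\|_Z,\qquad \|(\pm2\kk+\dx)^{-1}g\|_X\le\|g\|_Z.\label{p3}
\end{gather}
\end{lemma}

\begin{proof}
Up to a factor $\sqrt{2\pi}$, the two norms are the $H^{1+s}$-norm of $f(\cdot/\kk)$ and the $H^s$-norm of $\kk^{-1}f(\cdot/\kk)$ on a circle of length $2\pi\kk$. Since $\frac12<1+s<1$, \eqref{p1} and \eqref{p2} are the usual embedding and product estimates, with constants independent of the length.

By duality, multiplication by $f\in H^{1+s}$ is also bounded on $H^{-1-s}$. Since $|s|<1+s$, it is bounded on $H^s$ by interpolation. The bound on $\fint fg$ follows from Cauchy--Schwarz and $\|f\|_{H^{-s}_\kk}\le\kk^{-1-2s}\|f\|_{H^{1+s}_\kk}$. The last estimate is read off from the symbol.
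\end{proof}

\section{The Riccati equation and estimates on smooth solutions}\label{SEC:ric}

Let
\[
U=\kk\sigma_3+U_0,\qquad U_0=\begin{pmatrix}0&u\\ r&0\end{pmatrix},\qquad
V=i\begin{pmatrix}2\kk^2-ur&2\kk u+u'\\ 2\kk r-r'&ur-2\kk^2\end{pmatrix}.
\]
Equation \eqref{NLS} is equivalent \cite{ZS} to
\begin{equation}\label{ZC}
\dt U=V'-[U,V],
\end{equation}
which is the compatibility condition for
\begin{equation}\label{Lax}
\psi'=U\psi,\qquad \dt\psi=V\psi.
\end{equation}
The ratios $\psi_2/\psi_1$ and $\psi_1/\psi_2$ satisfy, respectively,
\begin{equation}\label{Ric}
m'+2\kk m=r-um^2,\qquad n'-2\kk n=u-rn^2.
\end{equation}
For the small periodic solutions $m,n$ constructed below, define
\begin{gather*}
\rho=um,\qquad A=\fint\rho,\qquad \phi=\dx^{-1}(\rho-A),\qquad h=e^{2\phi}m,\\
G=\frac1{1-mn}\begin{pmatrix}1+mn&-2n\\ 2m&-1-mn\end{pmatrix}.
\end{gather*}

\begin{lemma}\label{LEM:ric}
There is $\eps_0>0$ with the following property. Let $\kk$ be real, $|\kk|\ge1$, and $\eps=\|u\|_{Z_{|\kk|}}\le\eps_0$. Then each equation in \eqref{Ric} has exactly one solution of $X_{|\kk|}$-norm at most $2\eps_0$. These solutions are smooth in $(u,\kk)$, Lipschitz in $u$, and one derivative more regular than $u$. Moreover:

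\textup{(i)} We have $\|m\|_X,\|n\|_X\le2\eps$ and
\[
\|h\|_X+|\kk|\|\partial_\kk m\|_X\les\eps,\qquad |A|+\|\phi\|_\infty\les\eps^2,
\]
and multiplication by $e^{2\Re\phi}$ is uniformly bounded on $X$.

\textup{(ii)} If $\|u\|_{H^s}\le R$, then
\begin{equation}\label{approx}
\|(2\kk+\dx)h-r\|_{H^s}+\|\kk(G-\sigma_3)-U_0\|_{H^s}\le C_R\|u\|_{H^s_{|\kk|}}.
\end{equation}
\end{lemma}

\begin{proof}
We treat $\kk>0$; the other case is identical. By \eqref{p1} and \eqref{p3}, the map $m\mapsto(2\kk+\dx)^{-1}(r-um^2)$ is a contraction on the ball, and similarly for $n$. The dependence on parameters and the bound on $\partial_\kk m$ follow from the implicit function theorem. Regularity follows by bootstrapping in \eqref{Ric}.

By \eqref{p3}, $|A|+\|\rho\|_Z\les\eps^2$. Hence $\|(1-P_{\le\kk})\phi\|_X\les\eps^2$. For $f\in L^\infty$, \eqref{p2} and \eqref{p3} give $|\fint umP_{\le\kk}f|\les\eps^2\|f\|_\infty$. Therefore $\|P_{\le\kk}\rho\|_1\les\eps^2$, and
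\[
\|P_{\le\kk}\phi\|_\infty+\kk^{-1}\|P_{\le\kk}\phi'\|_\infty\les\eps^2.
\]
By \eqref{p1} and \eqref{p2}, both $e^{2\phi}$ and $e^{2\Re\phi}$ act boundedly on $X$. This proves (i).

For (ii), we have $\|m\|_{H^{1+s}}+\|n\|_{H^{1+s}}\les\|u\|_{H^s_\kk}$, and so $\|\phi\|_{H^{1+s}}\les R\|u\|_{H^s_\kk}$. Now apply \eqref{p1} and \eqref{p3} with parameter $1$ to the identities
\begin{gather*}
(2\kk+\dx)h=e^{2\phi}\big(r+(\rho-2A)m\big),\qquad G_{11}-1=nG_{21},\\
\kk G_{21}=\frac{r-um^2-m'}{1-mn},\qquad \kk G_{12}=\frac{u-rn^2-n'}{1-mn}.\qedhere
\end{gather*}
\end{proof}

Replacing $u$ by $e^{i\theta}u$ multiplies $m$ and $h$ by $e^{-i\theta}$ and leaves $\rho,A,\phi$ unchanged. By uniqueness, $n(-\kk)=\sigma\overline{m(\kk)}$. Also $(mn)'=(um+rn)(1-mn)$, so $um+rn$ is the derivative of a periodic function. Thus
\begin{equation}\label{sym}
G_{12}(-\kk)=-\sigma\overline{G_{21}(\kk)},\qquad \fint rn=-A.
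\end{equation}
The matrix $G$ has eigenvectors $(1,m)^T$ and $(n,1)^T$, with eigenvalues $1$ and $-1$. It therefore satisfies $G'=[U,G]$.

Consider now any smooth curve $u(t)$ with $\|u(t)\|_{Z_{|\kk|}}<\eps_0$ that satisfies \eqref{ZC} for \emph{some} smooth, periodic, traceless $V$. Solve \eqref{Lax} with $\psi|_{t=0}=e^{(\kk+A)x+\phi}(1,m)^T$. The Floquet multiplier of $\psi$ does not depend on $t$, so $\psi_2/\psi_1$ remains a periodic solution of \eqref{Ric}. By uniqueness and continuity in $t$, it equals $m(t)$ for all $t$. Hence $A$ is conserved, and
\begin{equation}\label{psi}
\psi=e^{(\kk+A)x+\phi+c(t)}(1,m)^T,\qquad c(0)=0.
\end{equation}
In the same way, \eqref{Lax} has a solution $\chi$ parallel to $(n,1)^T$, and so $\dt G=[V,G]$.

For a traceless matrix $B$, put $\jb B=B\psi\wedge\psi$. Then
\begin{equation}\label{br}
\jb{\sigma_3}=2e^{2(\kk+A)x+2c}h,\qquad \dx\jb B=\jb{B'-[U,B]},\qquad \dt\jb{\sigma_3}=\jb{[\sigma_3,V]}.
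\end{equation}

The next lemma is essentially from \cite{KVZ}. We include the short proof because we need it for several flows.

\begin{lemma}\label{LEM:apr}
After decreasing $\eps_0$, there is $\eps_1>0$ with the following property. Let $u(t)$ be a continuous curve in $H^s$ with $\|u(0)\|_{Z_{\kk_0}}\le\eps_1$. Suppose that every $A(\ld)$, $\ld\ge\kk_0$, is constant as long as $\|u(t)\|_{Z_{\kk_0}}<\eps_0$. Then $\|u(t)\|_{Z_{\kk_0}}\le\eps_0/2$ for all $t$, and
\begin{equation}\label{apr}
\|u(t)\|_{H^s_\kk}\sim\|u(0)\|_{H^s_\kk}\qquad\text{for all }\kk\ge\kk_0.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Ric} and \eqref{p3},
\[
\sigma\Re A(\ld)=\sum_k\frac{2\ld|\widehat u(k)|^2}{4\ld^2+k^2}+O(\|u\|_{Z_\ld}^4).
\]
We have $\int_\kk^\infty\frac{\ld^{1+2s}}{4\ld^2+k^2}d\ld\sim(\kk^2+k^2)^s$. Using \eqref{mono} and $s>-\frac12$ for the error term, we obtain
\begin{equation}\label{en}
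\mathcal E_\kk(u):=\sigma\kk^{-1-2s}\int_\kk^\infty\ld^{2s}\Re A(\ld)\,d\ld=\mathcal Q_\kk(u)+O(\|u\|_{Z_\kk}^4),
\end{equation}
where $\mathcal Q_\kk$ is a quadratic form comparable to $\|u\|_{Z_\kk}^2$. Thus $\mathcal E_\kk\sim\|u\|_{Z_\kk}^2$ if $\eps_0$ is small. The claim follows by a continuity argument.
\end{proof}

By \eqref{mono}, every bounded set of data in $H^s$ satisfies the smallness hypothesis for some $\kk_0$. From now on $\kk_0$ is chosen in this way and $\kk\ge\kk_0$. Bounded sets of smooth data have bounded orbits, and precompact sets have precompact orbits.

\begin{lemma}\label{LEM:g}
Let $u$ be a smooth solution of \eqref{NLS}, and set
\[
F(\kk,t)=\int_0^t\fint\rho^2\,dt',\qquad g=e^{-4i\sigma\mu t+2iF}h.
\]
Then $\dt g=\cL g$, where
\begin{equation}\label{L}
\cL g=i\big(-g''-4Ag'-4A(A+2\kk)g+2(\dx+2\kk+2A)(\rho g)\big).
\end{equation}
Moreover,
\begin{equation}\label{ImF}
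|\Im F(\kk,t)-\Im F(\kk,t')|\les1+\kk|t-t'|.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{Ric}, $u'm=\rho'-ur+2\kk\rho+\rho^2$. Hence \eqref{Lax} gives
\begin{equation}\label{logpsi}
\dt\psi_1=i(2\kk^2-2ur+4\kk\rho+\rho^2+\rho')\psi_1.
\end{equation}
Dividing by $\psi_1$ and averaging in $x$, we find
\begin{equation}\label{c}
c(t)=i\big((2\kk^2+4\kk A-2\sigma\mu)t+F\big).
\end{equation}
A direct computation shows that $[\sigma_3,V]=B'-[U,B]$ for $B=i(4\kk\sigma_3+2U_0)$. By \eqref{br},
\begin{equation}\label{cons}
\dt\jb{\sigma_3}=\dx\jb{i(4\kk\sigma_3+2U_0)}.
\end{equation}
With $w=\psi_1\psi_2$, we have $\jb{\sigma_3}=2w$ and $\jb{U_0}=2\rho w-w'$. Thus
\[
\dt w=i\dx(4\kk w-w'+2\rho w).
\]
By \eqref{c}, $w=e^{2(\kk+A)x+i(4\kk^2+8\kk A)t}g$. Substituting this gives \eqref{L}.

Next, \eqref{logpsi} yields $\dt|\psi_1|^2=-2(\dx+2\kk)(|\psi_1|^2\Im\rho)$. Therefore
\[
\frac d{dt}\fint e^{2\Re(c+\phi)}=-4(2\kk+\Re A)\fint e^{2\Re(c+\phi)}\Im\rho.
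\]
By Lemma \ref{LEM:ric} and \eqref{p3}, $|\fint e^{2\Re\phi}um|\les1$ and $e^{2\Re\phi}\sim1$. Hence $|\Re c(t)-\Re c(t')|\les1+\kk|t-t'|$, and \eqref{ImF} follows from \eqref{c}.
\end{proof}

\section{Well-posedness modulo phase rotations}\label{SEC:mod}

Let $d(u,v)=\inf_\theta\|u-e^{i\theta}v\|_{H^s}$. Consider the equation
\begin{equation}\label{kflow}
\dt u=\mathcal X_\kk(u):=2i\kk^3\big(G_{12}(\kk)-G_{12}(-\kk)\big).
\end{equation}
Since $G(\kk)'-[U(\ld),G(\kk)]=(\kk-\ld)[\sigma_3,G(\kk)]$, it follows from \eqref{sym} that \eqref{kflow} implies \eqref{ZC} at each spectral parameter $\ld\ne\pm\kk$, with
\[
V_\kk=i\kk^3\Big(\frac{G(\kk)}{\kk-\ld}+\frac{G(-\kk)}{\kk+\ld}\Big).
\]
So $A(\ld)$ is conserved, also for $\ld=\kk$ by continuity. By Lemmas \ref{LEM:ric} and \ref{LEM:apr}, \eqref{kflow} has a global flow $\Phi^\kk_t$ on smooth data with $\|u\|_{Z_{\kk_0}}\le\eps_1$. This flow obeys \eqref{apr}, and it is Lipschitz in $H^s$, with a constant depending on $\kk$ and $T$ for $|t|\le T$. By \eqref{br}, along this flow and at the parameter $\ld$,
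\begin{equation}\label{kcons}
\dt\jb{\sigma_3}=\dx\jb{B_\kk},\qquad B_\kk=i\kk^3\Big(\frac{G(\kk)}{(\kk-\ld)^2}-\frac{G(-\kk)}{(\kk+\ld)^2}\Big).
\end{equation}

Along \eqref{NLS}, the identities $\dt G=[V,G]$ and $G'=[U,G]$ give
\[
\dt G_{12}=i(G_{12}''-4urG_{12}+2u^2G_{21}).
\]
With \eqref{sym}, this says that $\mathcal X_\kk(\Phi_tu)$ solves the linearization of \eqref{NLS}. Hence $D\Phi_t(u)\mathcal X_\kk(u)=\mathcal X_\kk(\Phi_tu)$. Consequently the curve
\begin{equation}\label{curve}
\tau\mapsto\Phi_\tau\Phi^\kk_{t-\tau}u,
\end{equation}
which joins $\Phi^\kk_tu$ to $\Phi_tu$, is driven by the difference of the two vector fields. It satisfies \eqref{ZC} with $V-V_\kk$ in place of $V$.

\begin{proposition}\label{PROP:mod}
Let $K$ be a set of smooth functions that is precompact in $H^s$. Then
\[
\lim_{\kk\to\infty}\ \sup_{u\in K,\ |t|\le T}d(\Phi_tu,\Phi^\kk_tu)=0.
\]
\end{proposition}

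\begin{proof}
Otherwise there are $\kk_j\to\infty$, $u_j\in K$ and $|t_j|\le T$ along which the distance stays bounded below. By \eqref{apr}, the corresponding curves \eqref{curve} lie in a compact subset of $H^s\setminus\{0\}$. Passing to a subsequence, their endpoints converge to some $u_*$ and $u^*$ with $d(u_*,u^*)>0$. The two limits have the same $A(\ld)$ for every $\ld\ge\kk_0$.

Fix $\ld\ge\kk_0$, and form $h$ and $c$ at this parameter. By \eqref{approx},
\[
E_j:=i(4\ld\sigma_3+2U_0)-B_{\kk_j}\longrightarrow0\quad\text{in }H^s,
\]
uniformly along the curves. Subtracting \eqref{kcons} from \eqref{cons} gives
\[
\partial_\tau(e^{2c}h)=\tfrac12e^{2c}(\dx+2\ld+2A)\big[e^{2\phi}\big(2E_{j,11}m+E_{j,12}m^2-E_{j,21}\big)\big].
\]
The map $u\mapsto h$ is continuous and vanishes only at $u=0$. So $\|h\|_{H^{s-1}}$ is bounded below on the curves, and
\[
\|\partial_\tau(e^{2c}h)\|_{H^{s-1}}\le o(1)\|e^{2c}h\|_{H^{s-1}}.
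\]
By Gronwall's inequality, the values of $e^{2c}h$ at the two endpoints differ by $o(1)$. Hence $h[u^*]$ is a scalar multiple of $h[u_*]$.

Now let $\ld\to\infty$. By \eqref{approx}, $u^*=zu_*$ for some $z\in\mathbb C$. By \eqref{en}, $1=\mathcal E_\ld(u^*)/\mathcal E_\ld(u_*)\to|z|^2$. Thus $d(u_*,u^*)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:3}\,\textup{(iii)}]
Let smooth data $u_j$ converge in $H^s$. For each fixed $\kk$, the sequence $\Phi^\kk_tu_j$ is Cauchy in $C_TH^s$. By Proposition \ref{PROP:mod},
\begin{equation}\label{Cauchy}
\sup_{|t|\le T}d(\Phi_tu_j,\Phi_tu_l)\to0\qquad\text{as }j,l\to\infty.
\end{equation}
Interlacing two sequences shows that the limit depends only on $\lim u_j$. A diagonal argument shows that it depends continuously on this datum.
\end{proof}

\section{Strichartz estimate and control of the phase}\label{SEC:phase}

We use the following short-time estimate. Let $I\ni t_0$ be an interval with $|I|\le N^{-1}$, and suppose that $\dt y+iy''=f_1+f_2$, where all three functions have frequencies $|k|\le2N$. Then
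\begin{equation}\label{Str}
\|y\|_{L^4_IL^\infty_x}\les\|y(t_0)\|_2+\|f_1\|_{L^1_IL^2_x}+\|f_2\|_{L^{4/3}_IL^1_x}.
\end{equation}
This is the consequence \cite{KeT} of the dispersive bound $|t|^{-1/2}$, which holds at these frequencies for $|t|\les N^{-1}$ \cite{BGT}.

In this section, $u$ is a smooth solution of \eqref{NLS}, $T\ge1$, and $\eps(\kk)=\|u(0)\|_{Z_\kk}$.

\begin{lemma}\label{LEM:Y}
With $\eps=\eps(\kk)$,
\[
\int_{-T}^T\big(\|m\|_\infty^2+\|n\|_\infty^2\big)dt\les_T\eps^4+\eps^2\kk^{-\frac12}.
\]
\end{lemma}

\begin{proof}
We have $n(x)=-\sigma\overline{\check m(-x)}$, where $\check m$ is formed from the solution $u(-x,t)$. It thus suffices to estimate $Y(t)=\|m(t)\|_\infty\sim\|h(t)\|_\infty$.

Let $N,K$ range over $\{\kk,2\kk,4\kk,\dots\}$. Put $P_\kk=P_{\le\kk}$, and $P_N=P_{\le N}-P_{\le N/2}$ for $N>\kk$. Let $\eps_N=(\kk/N)^{\frac12+s}\eps$ and $b=mh$. By \eqref{p1}, $\|b\|_\infty\les Y^2$ and $\|b\|_X\les\eps Y$. Hence
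\[
\|P_{\le8N}u\|_2\les N^{\frac12}\eps_N,\qquad \|P_Nh\|_2\les N^{-\frac12}\eps_N,\qquad \|P_Nb\|_2\les N^{-\frac12}\eps_NY.
\]
Split $\rho h=ub$ as $uP_{\le N}b+\sum_{K>N}uP_Kb$. By the frequency supports,
\[
\|P_N(uP_{\le N}b)\|_2\les N^{\frac12}\eps_NY^2,\qquad
\sum_{K>N}\|P_N(uP_Kb)\|_1\les\sum_{K>N}\eps_K^2Y\les\eps_N^2Y.
\]

Let $I\subset[-T,T]$ be an interval such that
\begin{equation}\label{I}
\int_I\big(N^2Y^2+N^2\eps^4+N\big)dt\le1.
\end{equation}
Then $|I|\le N^{-1}\le\kk^{-1}$. By \eqref{ImF}, a suitable constant multiple of $g$ equals $z(t)h$ on $I$, with $|z(t)|\sim1$. Apply \eqref{Str} to $P_N$ of the equation $\dt g=\cL g$. The terms $Ag'$ and $A(A+2\kk)g$ contribute at most $C|I|N^{1/2}\eps_N$. We obtain
\begin{align*}
\|P_Nh\|_{L^4_IL^\infty_x}&\les N^{-\frac12}\eps_N+N^{\frac32}\eps_N\int_IY^2dt+N\eps_N^2|I|^{\frac14}\Big(\int_IY^2dt\Big)^{\frac12}\\
&\les N^{-\frac12}\eps_N.
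\end{align*}

Set $\Theta=\int_{-T}^T(Y^2+\eps^4+\kk^{-1})dt$. We can partition $[-T,T]$ into $O(N^2\Theta)$ intervals satisfying \eqref{I}. Summing fourth powers gives $\|P_Nh\|_{L^4_TL^\infty_x}\les\eps_N\Theta^{1/4}$. Summing in $N$ and using H\"older's inequality, we get $\int_{-T}^TY^2dt\les_T\eps^2\Theta^{1/2}$. The lemma follows from Young's inequality.
\end{proof}

\begin{proposition}\label{PROP:F}
Set $F(\infty,t)=0$. For $\kk_0\le\kk<\kk'\le\infty$ and $|t|\le T$,
\[
|F(\kk,t)-F(\kk',t)|\les_T\int_\kk^{\kk'}\big(\eps(\ld)^6+\ld^{-1}\eps(\ld)^2\big)d\ld.
\]
\end{proposition}

\begin{proof}
With $\psi$ and $\chi$ as in Section \ref{SEC:ric}, the Wronskian $\psi\wedge\chi$ is constant in $(x,t)$. Put
\[
\Gamma=\frac{\partial_\kk\psi\wedge\chi}{\psi\wedge\chi}=(1+\partial_\kk A)x+\partial_\kk\phi+\partial_\kk c-\frac{n\,\partial_\kk m}{1-mn}.
\]
Differentiating \eqref{Lax} in $\kk$ gives
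\[
\Gamma'=\frac{1+mn}{1-mn},\qquad \dt\Gamma=4i\kk\Gamma'+2i\,\frac{um-rn}{1-mn}.
\]
Average the second identity in $x$. Use \eqref{c}, $\fint\Gamma'=1+\partial_\kk A$, and $\fint(um-rn)=2A$. The result is
\[
\partial_\kk F(\kk,t)=2\int_0^t\fint\frac{mn(um-rn)}{1-mn}\,dt'-i\Big[\fint\frac{n\,\partial_\kk m}{1-mn}\Big]_0^t.
\]
By \eqref{p1} and \eqref{p3}, the inner average in the first term is $O\big(\eps^2(\|m\|_\infty^2+\|n\|_\infty^2)\big)$. The boundary term is $O(\kk^{-1}\eps^2)$. By Lemma \ref{LEM:Y},
\[
|\partial_\kk F|\les_T\eps^6+\eps^4\kk^{-\frac12}+\kk^{-1}\eps^2\les\eps^6+\kk^{-1}\eps^2.
\]
Finally, $|F(\kk,t)|\les|t|\mu\,\eps(\kk)^2\to0$ as $\kk\to\infty$.
\end{proof}

\section{Well-posedness and ill-posedness of the Wick ordered cubic NLS}\label{SEC:wick}

In this section we take $s=-\frac25$ in the definitions of $X$ and $Z$. For a smooth solution $v$ of \eqref{WNLS}, the function in Lemma \ref{LEM:g} is $g=e^{2iF}h[v]$.

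\begin{lemma}\label{LEM:conv}
Let $v_j$ be smooth solutions of \eqref{WNLS} with $v_j(0)\to u_0\ne0$ in $H^s$. For each $\kk\ge\kk_0$, the sequence $g_j=e^{2iF_j}h[v_j]$ converges in $C_TH^{1+s}$.
\end{lemma}

\begin{proof}
By \eqref{apr} and \eqref{ImF}, for large $j$ the $g_j(t)$ lie in a compact subset of $H^{1+s}\setminus\{0\}$. By \eqref{L}, $\dt g_j$ is bounded in $H^{s-1}$. So $(g_j)$ is precompact in $C_TH^{1+s}$.

Since $\rho$ is invariant under phase rotations, \eqref{Cauchy} shows that $\rho_j$ converges in $C_TH^s$. All limit points of $(g_j)$ therefore solve one and the same linear equation $\dt g=\cL g$, with $g(0)=h[u_0]$. By \eqref{Cauchy} again, any two limit points satisfy $\tilde g(t)=z(t)g(t)$ for a scalar $z(t)$. As $g(t)\ne0$, the function $z$ is $C^1$ and $(\dt z)g=0$. Hence $z\equiv1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:3}\,\textup{(i)}]
Let $s'\in[-\frac13,0)$, and let smooth data $v_j(0)$ converge to $u_0$ in $H^{s'}$. As in Section \ref{SEC:mod}, it suffices to show that $v_j$ converges in $C_TH^{s'}$. By Lemma \ref{LEM:apr} with exponent $s'$, the orbits lie in a compact subset of $H^{s'}$. So convergence in $C_TH^s$ is enough. By \eqref{apr} we may assume $u_0\ne0$.

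For a datum $f$, put
\[
e(\ld)^2=\ld^{\frac13}\|f\|_{Z_\ld}^2=\sum_k\ld^{\frac2{15}}(\ld^2+k^2)^{-\frac25}|\widehat f(k)|^2.
\]
Termwise estimates give
\[
\sup_{\ld\ge\kk}e(\ld)^2+\int_\kk^\infty e(\ld)^2\frac{d\ld}\ld\les\|f\|_{H^{-1/3}_\kk}^2.
\]
Since $\|f\|_{Z_\ld}^6=e(\ld)^6/\ld$, Proposition \ref{PROP:F} yields
\[
\sup_{|t|\le T}|F_j(\kk,t)|\les_T\|v_j(0)\|_{H^{-1/3}_\kk}^6+\|v_j(0)\|_{H^{-1/3}_\kk}^2.
\]
The right-hand side tends to zero as $\kk\to\infty$, uniformly in $j$. Together with \eqref{approx}, this gives
\[
\lim_{\kk\to\infty}\sup_j\|(2\kk+\dx)g_j-\sigma\bar v_j\|_{C_TH^s}=0.
\]
By Lemma \ref{LEM:conv}, $(v_j)$ is Cauchy in $C_TH^s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:3}\,\textup{(ii)}]
Choose a real $W\in C_c^\infty(\R)$ with $\int(W')^2<\int W^4$. For integers $N\gg1$, let
\[
v_N(0)=v(0)+e^{iNx}\ell W(\ell x),\qquad \ell=\Lambda N^{\frac23},\qquad |x|\le\pi.
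\]
For $a<0$, the perturbation has $H^a$-norm $O(N^{a+\frac13})$, which tends to zero if $a<-\frac13$. The quantity $\|(\dx-iN)v_N\|_2^2-\|v_N\|_4^4$ is conserved, being a combination of energy, momentum and mass. Fix $\Lambda$ so large that it is at most $-N^2$ for all large $N$.

The mass is $O(N^{2/3})$. Apply $\|f\|_\infty^2\les\|f\|_2^2+\|f\|_2\|f'\|_2$ to $f=e^{-iNx}v_N$. This gives, for all times,
\begin{equation}\label{sol}
\|v_N\|_4^4\ge N^2,\qquad \|(\dx-iN)v_N\|_2\les N,\qquad \|v_N\|_\infty\les N^{\frac23}.
\end{equation}

Fix $\delta\in(0,1)$ and consider $\kk=\delta N$. The norms of $(2\kk+\dx)^{-1}$ on $L^\infty$ and from $L^2$ to $L^\infty$ are $O(\kk^{-1})$ and $O(\kk^{-1/2})$. By \eqref{Ric}, $\|m\|_\infty\les_\delta N^{-1/3}$. Let $r=-\bar v_N$ and $m_0=r/(2\kk-iN)$. Then
\[
(2\kk+\dx)(m-m_0)=-v_Nm^2-\frac{r'+iNr}{2\kk-iN},
\]
so $\|m-m_0\|_\infty\les_\delta N^{-1/2}$ by \eqref{sol}. Therefore
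\[
\fint\rho^2=\frac{\|v_N\|_4^4}{(2\kk-iN)^2}+O_\delta\big(N^{\frac23-\frac13-\frac12}\big),
\]
and
\begin{equation}\label{low}
\liminf_{N\to\infty}|F_N(\delta N,T)|\ge T/5.
\end{equation}

Suppose that $v_N\to v$ in $C([0,T];\mathcal D')$. By \eqref{apr}, the convergence holds in $C([0,T];H^s)$. Fix $\kk\ge\kk_0$, and apply Lemma \ref{LEM:conv} to $(v_N)$ interlaced with the constant sequence $v$. Since $h[v_N]\to h[v]\ne0$, we get $e^{2iF_N}\to e^{2iF}$ uniformly on $[0,T]$. The functions $F_N-F$ are continuous and vanish at $t=0$, so $F_N(\kk,T)\to F(\kk,T)$.

On the other hand, $\|v_N(0)\|_{Z_\ld}\les\ld^{-1/2}+\ld^{-1/10}N^{-1/15}$. Proposition \ref{PROP:F} with $\kk'=\delta N$ gives
\[
\limsup_{N\to\infty}|F_N(\delta N,T)|\le|F(\kk,T)|+C\big(\kk^{-1}+\delta^{\frac25}\big),
\]
with $C$ independent of $\kk$ and $\delta$. Letting $\kk\to\infty$ and then $\delta\to0$ contradicts \eqref{low}.
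\end{proof}

\section{Non-existence of solutions for $s>-\frac12$}\label{SEC:non}

\begin{proof}[Proof of Theorem \ref{THM:1}]
Denote the exponent in the theorem by $s'$, and fix $s\in(-\frac12,s')$. Let $u_j$ be smooth solutions whose data are bounded in $H^{s'}$, with masses $\mu_j\to\infty$. By \eqref{apr}, the $u_j$ are bounded in $L^\infty(\R;H^s)$, and $\|u_j(t)\|_{H^s_\kk}\les\kk^{s-s'}$ for $\kk\ge\kk_0$.

Put $R_j=(2\kk+\dx)h_j$. By \eqref{approx},
\begin{equation}\label{R}
\|R_j(t)-\sigma\bar u_j(t)\|_{H^s}\le C\kk^{s-s'}.
\end{equation}
By Lemma \ref{LEM:g},
\[
\dt R_j=i\Big(4\sigma\mu_j-2\fint\rho_j^2\Big)R_j+(2\kk+\dx)\cL_jh_j.
\]
The last term is bounded in $H^{s-2}$ by a constant $C_\kk$ independent of $j$ and $t$. Moreover,
\[
\Big|\fint\rho_j^2\Big|\le\mu_j\|m_j\|_\infty^2\le C\mu_j\kk^{-1-2s}.
\]
Multiply the equation by $\zeta\in C_c^\infty(\R)$, integrate in $t$, and divide by $4\mu_j$. With \eqref{R}, we obtain
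\[
\Big\|\int\zeta(t)\bar u_j(t)\,dt\Big\|_{H^{s-2}}\le C_\zeta\big(\kk^{s-s'}+\kk^{-1-2s}\big)+\frac{C_{\zeta,\kk}}{\mu_j}.
\]
Let $j\to\infty$ and then $\kk\to\infty$. Since the $u_j$ are bounded in $L^\infty(\R;H^s)$, it follows that $u_j\to0$ in $\mathcal D'(\T\times\R)$. This is the last assertion of the theorem.

Now suppose that $u$ satisfies (i) and (ii). The data $u_j(0)$ are bounded in $H^{s'}$. Their masses tend to infinity, because their weak limit is not in $L^2$. Hence $u=0$ on $\T\times(0,T)$. By continuity $u_0=0$, which contradicts $u_0\notin L^2$.
\end{proof}

\section{Density of smooth solutions for $s<-\frac12$}\label{SEC:dense}

From now on $\sigma=-1$, and spectral parameters are complex with positive real part. A two-soliton bound state \cite{SY}, rescaled to a small width, looks in $H^s$ like a Dirac mass with an oscillating coefficient. We tune one harmonic of this coefficient to be slow, and cancel the others by superposing many bound states. The main work is to show that such superpositions persist on the circle.

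\subsection{Two-solitons on the line}
We recall the Darboux transformation \cite{MS}. Let $\psi\ne0$ solve $\psi'=U(\kk)\psi$ for a potential $q$. Put
\[
\eta=\Re\kk,\qquad \Pi=\frac{\psi\psi^*}{|\psi|^2},\qquad \tilde q=q+4\eta\Pi_{12},\qquad D(\ld)=\ld+\bar\kk-2\eta\Pi.
\]
The following facts are checked by differentiation.
\begin{itemize}
\item $D(\ld)$ maps solutions for $(q,\ld)$ to solutions for $(\tilde q,\ld)$. It is invertible if $\Re\ld>0$ and $\ld\ne\kk$.
\item $(-\bar\psi_2,\bar\psi_1)^T/|\psi|^2$ is a solution for $(\tilde q,\kk)$, and transforming with it returns $q$.
\item $|\tilde q|^2=|q|^2+4\eta\Pi_{11}'$.
\item If $q$ solves NLS and $\dt\psi=V\psi$, then $\tilde q$ solves NLS.
\end{itemize}

Given solutions $\chi^{(1)},\chi^{(2)}$ for a potential $q^0$ at parameters $\kk_1\ne\kk_2$, transform first with $\chi^{(1)}$ and then with $D(\kk_2)\chi^{(2)}$. The result has the form
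\begin{equation}\label{two}
q^0+\mathcal S\big(\kk_1,\kk_2,[\chi^{(1)}],[\chi^{(2)}]\big),
\end{equation}
where $\mathcal S$ is a smooth function of the parameters and of the two directions in $\mathbb{CP}^1$.

For $p=(\kk_1,\kk_2,z_1,z_2)$ with $z_i\ne0$, let $Q_p$ be the potential obtained from $q^0=0$ and $\chi^{(i)}=(z_ie^{\kk_ix},e^{-\kk_ix})^T$. It is smooth in $p$ and decays exponentially with all its derivatives. We have $\|Q_p\|_{L^2(\R)}^2=4\Re(\kk_1+\kk_2)$. Moreover, $Q_{p(t)}$ solves NLS when $z_i(t)=z_ie^{4i\kk_i^2t}$. We use the compact family
\[
\mathcal K=\big\{p:\ \kk_1=\tfrac12,\ \kk_2=\tfrac a2,\ 1.4\le a\le1.5,\ |z_1|=|z_2|=1\big\}.
\]

\begin{lemma}\label{LEM:int}
For $p\in\mathcal K$,
\[
\int_\R Q_p\,dx=\sum_{k\in\Z}\gamma_k(a)z_1^{1-k}z_2^k,
\]
where the $\gamma_k$ are continuous, $|\gamma_k|\les(3/4)^{|k|}$, and $\gamma_{-1}<0$.
\end{lemma}

\begin{proof}
Carrying out the two transformations gives
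\[
Q_p=\frac{(a^2-1)(az_2\cosh x-z_1\cosh ax)}{H-2a\Re(z_2\bar z_1)},
\]
where
\[
H=\tfrac12(a-1)^2\cosh(a+1)x+\tfrac12(a+1)^2\cosh(a-1)x\ge a^2+1.
\]
Set $\varrho=2a/(H+\sqrt{H^2-4a^2})$, so that $\varrho\le1/a$. Expanding the Poisson kernel, we find
\[
\gamma_k=(a^2-1)\int_\R\frac{a\varrho^{|k-1|}\cosh x-\varrho^{|k|}\cosh ax}{\sqrt{H^2-4a^2}}\,dx.
\]
For $k=-1$ the numerator is $\varrho(a\varrho\cosh x-\cosh ax)$, which is negative for $x\ne0$.
\end{proof}

For $q\in L^2(\R)$ and $\Re\ld>0$, Volterra iteration gives Jost solutions $\psi^\mp$ with
\[
e^{-\ld x}\psi^-\to(1,0)^T\ \ (x\to-\infty),\qquad e^{\ld x}\psi^+\to(0,1)^T\ \ (x\to+\infty).
\]
As elements of $L^\infty$, these normalized functions are holomorphic in $\ld$ and smooth in $q$. The zeros of $\mathsf a(\ld;q)=\psi^-\wedge\psi^+$ are the eigenvalues. The Darboux matrices give
\[
\mathsf a(\ld;Q_p)=\prod_{i=1}^2\frac{\ld-\kk_i}{\ld+\bar\kk_i}.
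\]
The next lemma is a simple case of the soliton removal in \cite{MP,KT2}.

\begin{lemma}\label{LEM:rig}
On a neighborhood $\mathcal N$ of $\{Q_p:p\in\mathcal K\}$ in $L^2(\R)$, there is a Lipschitz map $q\mapsto\mathfrak p(q)=(\kk_1(q),\kk_2(q),z_1(q),z_2(q))$ with the following properties. We have $\mathfrak p(Q_p)=p$ for $p$ near $\mathcal K$. Each $\kk_i(q)$ is an eigenvalue, whose eigenfunction satisfies $\|\psi\|_{L^\infty}\les|\psi(0)|$. Finally,
\begin{equation}\label{rig}
\|q-Q_{\mathfrak p(q)}\|_{L^2}^2\les\|q\|_{L^2}^2-4\Re\big(\kk_1(q)+\kk_2(q)\big).
\end{equation}
\end{lemma}

\begin{proof}
The two zeros of $\mathsf a(\cdot\,;Q_p)$ are simple. They therefore persist for nearby $q$, and they and their eigenfunctions depend smoothly on $q$. The bound on the eigenfunctions follows by compactness.

Transform $q$ with the eigenfunction at $\kk_2(q)$, and then with the image of the eigenfunction at $\kk_1(q)$. Call the result $q^0$. For an eigenfunction, $\Pi_{11}$ passes from $1$ at $-\infty$ to $0$ at $+\infty$. Hence $\|q^0\|_{L^2}^2$ equals the right-hand side of \eqref{rig}. In particular, it is small if $\mathcal N$ is small.

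Reversing the two steps represents $q$ in the form \eqref{two}. The directions $[\chi^{(i)}(0)]$ are smooth functions of the eigenvalues and of the eigenfunctions at $x=0$. Define $z_i(q)=\chi^{(i)}_1(0)/\chi^{(i)}_2(0)$. For $q=Q_p$ this procedure undoes the construction of $Q_p$, so $\mathfrak p(Q_p)=p$. Thus $|z_i(q)|\sim1$ on a small $\mathcal N$.

On $x\ge0$, the ratio $y=\chi^{(i)}_2/\chi^{(i)}_1$ solves $y'+2\kk_iy=-\overline{q^0}-q^0y^2$ with $y(0)=1/z_i$. Duhamel's formula and a continuity argument show that $y$ is bounded and
\[
\|y-z_i^{-1}e^{-2\kk_ix}\|_{L^2(0,\infty)}\les\|q^0\|_{L^2}.
\]
The same reasoning applies to $1/y$ on $x\le0$. Since $\mathcal S$ is Lipschitz in the directions, \eqref{rig} follows.
\end{proof}

\subsection{Superposition on a long circle}
Fix distinct points $x_1,\dots,x_J\in[0,2\pi)$ and $T>0$. For $\mathbf p=(p_1,\dots,p_J)$, define on $\T_N=\R/2\pi N\Z$ the function
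\[
\mathbf Q_{\mathbf p}(x)=\sum_{j=1}^J\sum_{k\in\Z}Q_{p_j}(x-Nx_j-2\pi Nk).
\]
In this subsection $L^2(\T_N)$ carries Lebesgue measure, and constants may depend on the $x_j$ and on $T$.

\begin{proposition}\label{PROP:glue}
There is $c>0$ such that the following holds for large $N$. Let $p_j=(\kk_{1j},\kk_{2j},z_{1j},z_{2j})\in\mathcal K$, and suppose that any two of the $\kk_{ij}$ are either equal or at distance at least $N^{-3}$. Then the solution of NLS on $\T_N$ with $u(0)=\mathbf Q_{\mathbf p}$ satisfies
\[
\sup_{|t|\le N^2T}\|u(t)-\mathbf Q_{\mathbf p(t)}\|_{L^2(\T_N)}\le e^{-cN}.
\]
\end{proposition}

\begin{proof}
Divide $\T_N$ into arcs $I_j\ni Nx_j$ whose endpoints are at distance $\gtrsim N$ from $Nx_j$. Let $q_j(t)\in L^2(\R)$ be $u(t)\mathbf 1_{I_j}$, translated so that $Nx_j$ becomes the origin. Below, $c$ denotes various positive constants.

\smallskip\noindent
\emph{Step 1: Eigenvalues.} Let $M_j(\ld,t)$ be the propagator of $\psi'=(U(\ld)-\ld)\psi$ across $I_j$. The Hermitian part of $U(\ld)-\ld$ is nonpositive, so these propagators are contractions. By \eqref{ZC}, the trace $\Delta(\ld)$ of the ordered product of the $M_j$ is independent of $t$.

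At $t=0$, the potential on $I_j$ differs from the translate of $Q_{p_j}$ by $O(e^{-cN})$ in $L^1$. A fundamental matrix for $Q_{p_j}$ is the product of its two Darboux matrices with $e^{\ld x\sigma_3}$, and these matrices converge exponentially to diagonal limits. Hence
\[
M_j(\ld,0)=\operatorname{diag}\big(\mathsf a(\ld;Q_{p_j}),0\big)+O(e^{-cN})
\]
on the circle $|\ld-0.6|=0.3$. By the maximum principle,
\begin{equation}\label{disc}
\Delta(\ld)=\prod_{i,j}\frac{\ld-\kk_{ij}}{\ld+\kk_{ij}}+O(e^{-cN})\qquad\text{for }|\ld-0.6|\le0.3.
\end{equation}

Suppose now that $q_j(t)\in\mathcal N$, and let $\ld=\kk_i(q_j(t))$. Normalize the eigenfunction by $|\psi(0)|=1$. Let $\chi$ be a solution of $\chi'=U(\ld)\chi$ with $\chi(0)$ a unit vector orthogonal to $\psi(0)$. Then $|\psi|\les1$, $|\chi(x)|\le e^{|x|\Re\ld}$ and $|\psi\wedge\chi|=1$.

Write the translated arc as $[-\ell_-,\ell_+]$. Expressing the propagator through $\psi$ and $\chi$ gives
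\[
\|M_j(\ld,t)\|\les e^{-(\ell_-+\ell_+)\Re\ld}\big(e^{\ell_-\Re\ld}+e^{\ell_+\Re\ld}\big)\les e^{-cN}.
\]
Thus $|\Delta(\ld)|\les e^{-cN}$. By \eqref{disc}, there is $c_0>0$ such that
\begin{equation}\label{eig}
\kk_i(q_j(t))\text{ lies within }e^{-c_0N}\text{ of one of the numbers }\kk_{i'j'}.
\end{equation}
We decrease $c_0$ so that $e^{-c_0N}$ also bounds all errors below that come from the tails of the $Q_p$.

\smallskip\noindent
\emph{Step 2: Iteration.} Let $\vartheta=e^{-c_0N/4}$. We claim that for each integer $0\le k\le N^2T+1$ there is $\mathbf p^k$, with the same eigenvalues as $\mathbf p$, such that
\begin{equation}\label{ind}
\|u(k)-\mathbf Q_{\mathbf p^k}\|_{L^2}\le\vartheta,\qquad |\mathbf p^k-\mathbf p(k)|\le Ck\vartheta.
\end{equation}
This holds for $k=0$. Assume it holds for $k$.

Conservation of mass and energy bounds $u$ in $H^1(\T_N)$, hence in $L^\infty$, uniformly in $N$ and $t$. The function $\mathbf Q_{\mathbf p^k(t)}$ is bounded and solves NLS up to $O(e^{-c_0N})$ in $L^2$. Gronwall's inequality in $L^2$ gives
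\begin{equation}\label{unit}
\|u(k+t)-\mathbf Q_{\mathbf p^k(t)}\|_{L^2}\les\vartheta\qquad(0\le t\le1).
\end{equation}
So $q_j:=q_j(k+1)$ belongs to $\mathcal N$, and $\mathfrak p(q_j)=p_j^k(1)+O(\vartheta)$. Since $\vartheta\ll N^{-3}$, \eqref{eig} improves this to $|\kk_i(q_j)-\kk_{ij}|\le e^{-c_0N}$. Conservation of mass now yields
\begin{align*}
\sum_j\Big(\|q_j\|_{L^2}^2-4\Re\big(\kk_1(q_j)+\kk_2(q_j)\big)\Big)
&=\|u(0)\|_{L^2}^2-4\sum_{i,j}\kk_{ij}+O(e^{-c_0N})\\
&=O(e^{-c_0N}).
\end{align*}
By \eqref{rig}, $\|q_j-Q_{\mathfrak p(q_j)}\|_{L^2}\les e^{-c_0N/2}\ll\vartheta$ for every $j$.

Set $p_j^{k+1}=(\kk_{1j},\kk_{2j},z_1(q_j),z_2(q_j))$. The first bound in \eqref{ind} follows for $k+1$. So does the second, because $|\mathbf p^{k+1}-\mathbf p^k(1)|\les\vartheta$ and the evolution of the $z_i$ is a rotation when the $\kk_i$ are real.

By \eqref{ind} and \eqref{unit}, the error is $O(N^2\vartheta)$ for $0\le t\le N^2T$. Negative times are treated in the same way.
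\end{proof}

\subsection{Proof of Theorem \ref{THM:2}}
Let $s<-\frac12$. The map $y\mapsto\delta_y$ is continuous from $\T$ to $H^s$, and the Dirac masses span a dense subspace. It therefore suffices to approximate in $C_TH^s$ a finite sum
\[
f(t)=\sum_\nu c_\nu e^{i\omega_\nu t}\delta_{y_\nu},\qquad c_\nu\in\mathbb C,\quad \omega_\nu\in\R.
\]

Let $\gamma=\gamma_{-1}(\sqrt2)$, which is nonzero by Lemma \ref{LEM:int}. For a large integer $L$, choose real numbers $\alpha_\nu^\pm$ with
\[
L\gamma\big(e^{i\alpha_\nu^+}+e^{i\alpha_\nu^-}\big)=c_\nu.
\]
To each index $j=(\nu,\pm,l)$ with $1\le l\le L$, assign a point $x_j$ near $y_\nu$, all these points being distinct. Assign also the parameters $p_j\in\mathcal K$ given by
\[
a^2=2-\frac{\omega_\nu}{N^2},\qquad z_1=e^{i\alpha_\nu^\pm+2\pi il/L},\qquad z_2=e^{i\alpha_\nu^\pm+4\pi il/L}.
\]
For large $N$, Proposition \ref{PROP:glue} applies. If $u$ is the resulting solution, then $u_N(x,t)=Nu(Nx,N^2t)$ is a smooth solution of \eqref{NLS} on $\T$.

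The periodization of $NQ_p(N(x-x_j))$ has Fourier coefficients
\[
\frac1{2\pi}e^{-ikx_j}\int_\R Q_p(y)e^{-iky/N}dy.
\]
The integral is bounded, and it equals $\int Q_p+O(|k|/N)$, uniformly for $p\in\mathcal K$. Since $\sum_k(1+k^2)^s<\infty$, it follows that
\[
\Big\|u_N(t)-\sum_j\Big(\int_\R Q_{p_j(N^2t)}\,dy\Big)\delta_{x_j}\Big\|_{C_TH^s}\longrightarrow0\qquad\text{as }N\to\infty.
\]

Insert the expansion of Lemma \ref{LEM:int}. Summing over $l$ removes all terms except those with $k\equiv-1\pmod L$. The term $k=-1$ carries the time factor $e^{i(2-a^2)N^2t}=e^{i\omega_\nu t}$. Hence, uniformly in $t$,
\[
\sum_{\pm,\,l}\int_\R Q_{p_{(\nu,\pm,l)}(N^2t)}\,dy=c_\nu e^{i\omega_\nu t}+O\big(L(3/4)^L\big)+o_{N\to\infty}(1).
\]
Choose first $L$ large, then the points $x_j$ close to the $y_\nu$, and finally $N$ large. This makes $\|u_N-f\|_{C_TH^s}$ as small as we wish. \qed

\begin{thebibliography}{99}
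\bibitem{B} J. Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations, I}, Geom. Funct. Anal. 3 (1993).
\bibitem{BGT} N. Burq, P. G\'erard, N. Tzvetkov, \emph{Strichartz inequalities and the nonlinear Schr\"odinger equation on compact manifolds}, Amer. J. Math. 126 (2004).
\bibitem{CCT} M. Christ, J. Colliander, T. Tao, \emph{Ill-posedness for nonlinear Schr\"odinger and wave equations}, arXiv:math/0311048.
\bibitem{D} A. Deya, \emph{Cubic NLS on the circle with white-noise initial data: a strong solution}, arXiv:2612.12903.
\bibitem{GH} A. Gr\"unrock, S. Herr, \emph{Low regularity local well-posedness of the derivative nonlinear Schr\"odinger equation with periodic initial data}, SIAM J. Math. Anal. 39 (2008).
\bibitem{GO} Z. Guo, T. Oh, \emph{Non-existence of solutions for the periodic cubic NLS below $L^2$}, Int. Math. Res. Not. (2018), 1656--1729.
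\bibitem{HKV} B. Harrop-Griffiths, R. Killip, M. Vi\c san, \emph{Sharp well-posedness for the cubic NLS and mKdV in $H^s(\R)$}, Forum Math. Pi 12 (2024), e6.
\bibitem{JS} R. Jerrard, D. Smets, \emph{On Schr\"odinger maps from $T^1$ to $S^2$}, Ann. Sci. \'Ec. Norm. Sup\'er. 45 (2012).
\bibitem{KeT} M. Keel, T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).
\bibitem{KV} R. Killip, M. Vi\c san, \emph{KdV is well-posed in $H^{-1}$}, Ann. of Math. 190 (2019).
\bibitem{KVZ} R. Killip, M. Vi\c san, X. Zhang, \emph{Low regularity conservation laws for integrable PDE}, Geom. Funct. Anal. 28 (2018).
\bibitem{Ki} N. Kishimoto, \emph{A remark on norm inflation for nonlinear Schr\"odinger equations}, Commun. Pure Appl. Anal. 18 (2019).
\bibitem{KT1} H. Koch, D. Tataru, \emph{Conserved energies for the cubic nonlinear Schr\"odinger equation in one dimension}, Duke Math. J. 167 (2018).
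\bibitem{KT2} H. Koch, D. Tataru, \emph{Multisolitons for the cubic NLS in 1-d and their stability}, Publ. Math. Inst. Hautes \'Etudes Sci. 139 (2024).
\bibitem{KTz} H. Koch, N. Tzvetkov, \emph{On the local well-posedness of the Benjamin--Ono equation in $H^s(\R)$}, Int. Math. Res. Not. (2003).
\bibitem{MS} V. Matveev, M. Salle, \emph{Darboux transformations and solitons}, Springer, 1991.
\bibitem{MP} T. Mizumachi, D. Pelinovsky, \emph{B\"acklund transformation and $L^2$-stability of NLS solitons}, Int. Math. Res. Not. (2012).
\bibitem{M} L. Molinet, \emph{On ill-posedness for the one-dimensional periodic cubic Schr\"odinger equation}, Math. Res. Lett. 16 (2009).
\bibitem{OS} T. Oh, C. Sulem, \emph{On the one-dimensional cubic nonlinear Schr\"odinger equation below $L^2$}, Kyoto J. Math. 52 (2012), 99--115.
\bibitem{OW1} T. Oh, Y. Wang, \emph{On the ill-posedness of the cubic nonlinear Schr\"odinger equation on the circle}, arXiv:1508.00827.
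\bibitem{OW2} T. Oh, Y. Wang, \emph{Global well-posedness of the one-dimensional cubic nonlinear Schr\"odinger equation in almost critical spaces}, J. Differential Equations 269 (2020).
\bibitem{P} Q. Peng, \emph{Sharp nonuniqueness for singular solutions of the one-dimensional periodic cubic NLS}, arXiv:2608.07866.
\bibitem{SY} J. Satsuma, N. Yajima, \emph{Initial value problems of one-dimensional self-modulation of nonlinear waves in dispersive media}, Progr. Theoret. Phys. Suppl. 55 (1974).
\bibitem{ZS} V. Zakharov, A. Shabat, \emph{Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media}, Soviet Phys. JETP 34 (1972).
\bibitem{ZT} V. Zakharov, L. Takhtadzhyan, \emph{Equivalence of the nonlinear Schr\"odinger equation and the equation of a Heisenberg ferromagnet}, Theoret. and Math. Phys. 38 (1979).
\end{thebibliography}

\end{document}
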